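\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{hypinner}{Hypothesis}
\newenvironment{hyp}[1]{\renewcommand\thehypinner{#1}\hypinner}{\endhypinner}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\epsilon}
\newcommand{\im}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Almost global existence for Schr\"odinger flows and Landau--Lifshitz equations on tori and compact homogeneous spaces}
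\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an abstract theorem of almost global existence for a class of quasilinear Hamiltonian Schr\"odinger systems in any space dimension: data of size $\e$ in $H^s$ give solutions of size $O(\e)$ in the same space up to time $\e^{-r}$, for every $r$ and $s\ge s_r$. The domain can be any flat torus, a sphere, a compact Lie group or a compact normal homogeneous space. The theorem applies to the Schr\"odinger flow into any almost K\"ahler manifold near a typical minimum of a potential, and to the Landau--Lifshitz equation for almost every anisotropy. It also gives the $H^s$ stability of almost all linearly stable spin waves of the Schr\"odinger map equation. The proof combines a Birkhoff normal form for the low modes with a time dependent linear normal form on each dyadic shell of high modes.
\end{abstract}

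\tableofcontents

\section{Introduction}

On a compact manifold linear waves do not decay, so even small solutions of a Hamiltonian PDE may eventually move their energy to high frequencies and lose regularity. One speaks of \emph{almost global existence} when this is excluded on all polynomial time scales: for every $r$, and for $s$ large, a datum of size $\e$ in $H^s$ generates a solution which exists and keeps size $O(\e)$ for $|t|\le\e^{-r}$.

For \emph{semilinear} equations the theory is well developed. It covers dimension one \cite{Bam,BG}, Zoll manifolds \cite{BDGS}, plane waves on the standard torus \cite{FGL}, arbitrary flat tori \cite{BFM}, and manifolds with globally integrable geodesic flow \cite{BFLM}. Existence over the same times is known on any compact manifold \cite{BBGI}. For \emph{quasilinear} equations there are results in dimension one \cite{Del1,BD,FI1,BMM} and for the Klein--Gordon equation on spheres \cite{Del2}. When the dispersion is superlinear, the nonlinearity contains derivatives and the dimension is at least two, the results we know of reach only a fixed power of $\e$. The time is $\e^{-4}$ for some cubic quasilinear Schr\"odinger equations \cite{FGI} and $\e^{-2}$ for quadratic derivative Schr\"odinger equations \cite{FM}. For gravity-capillary water waves it is $\e^{-5/3+}$ in \cite{IP} and $\e^{-2}$ in \cite{FMM}. The introduction of \cite{FMM} explains why the one dimensional methods break down, and presents the higher dimensional quasilinear problem as open.

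In the present paper we solve this problem for the basic geometric equation of Schr\"odinger type, the Schr\"odinger flow with a potential
\begin{equation}\label{flow}
\partial_tu=\mathbf J(u)\big(\tau(u)-\nabla W(u)\big),\qquad u(t):M\to\mathcal N .
\end{equation}
Here $\mathcal N$ is a symplectic manifold with a compatible almost complex structure $\mathbf J$, and $\tau$ is the tension field. For $\mathcal N=S^2$ this is the Landau--Lifshitz equation of ferromagnetism. We prove almost global existence, with no loss of derivatives, near any minimum of $W$ whose Hessian is positive and avoids a set of measure zero. The dimensions of $M$ and $\mathcal N$ are arbitrary, and $M$ can be any flat torus or, more generally, any compact normal homogeneous space. The same abstract theorem applies to the Schr\"odinger map equation, which has no potential, near its spin wave solutions. To our knowledge these are the first almost global results for quasilinear equations of Schr\"odinger type on compact manifolds of dimension larger than one.

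The local theory of Schr\"odinger flows is classical \cite{SSB,DW,Chi}; see also \cite{FI2}. On $\R^d$, $d\geq2$, small Schr\"odinger maps into $S^2$ are global \cite{BIKT}, by arguments which rely on dispersion. In the opposite direction, resonant quasilinear Schr\"odinger equations on the two dimensional torus can have small solutions whose Sobolev norms become large \cite{CGIS}.

\medskip
\noindent{\bf Scheme of the proof.} We fix a threshold $L\simeq\e^{-\kappa}$, with $\kappa$ small, and estimate the modes below and above $L$ by two independent arguments. Splittings of this kind are used for semilinear equations in \cite{BFG,BFM}.

For the low modes we put in Birkhoff normal form the Galerkin truncation of the Hamiltonian at frequency $L^2$. In finite dimension the derivatives in the nonlinearity and the small divisors cost only powers of $L$, and the discarded modes are too small to affect those below $L$.

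For the high modes we work on one dyadic shell of frequencies, of size $N\geq L$, at a time. Up to a negligible error, the solution satisfies there the equation linearized at its own low frequency part. Because the metric of the target is compatible with the symplectic form, a pointwise symplectic change of frame turns the principal part into the Laplacian. What remains is a time dependent, matrix valued perturbation of first order, of size about $\e N$. If $N$ is at most a fixed power of $\e^{-1}$, we remove the matrix elements whose divisor exceeds $NL^{-1/2}$. The other elements connect the modes in clusters of diameter $o(N)$, so they cannot carry energy across the shell. If $N$ is larger, a smooth function of the instantaneous Hamiltonian varies so slowly that it serves as an invariant.

The clustering argument is due to Bourgain \cite{Bou}; see \cite{BM} for general tori and \cite{BP} for Lie groups. Resonant zones wide enough for unbounded perturbations of linear equations appear in \cite{BLM,BL}. Those papers use pseudodifferential calculus, while we use the smallness of $\e$, which allows us to treat systems. From \cite{BFLM} we take two devices: the locality of an operator is measured by the distance between the vector labels of the eigenspaces, and the nonresonance condition is formulated in terms of bands of eigenvalues.

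The method has two limitations. It needs the eigenvalues of the principal symbol to be independent of the solution, so it does not apply to general quasilinear equations or to water waves. It also needs a nonresonance condition, which fails for the Schr\"odinger map equation near constant maps.

\section{The abstract theorem}

Let $M$ be a compact connected Riemannian manifold of dimension $d$, without boundary, and let $J$ be the standard symplectic matrix on $\R^{2n}$. We study systems of the form
\begin{equation}\label{eq}
\partial_tw=F(w):=J\nabla H(w),\qquad w(t):M\to\R^{2n},
\end{equation}
where $\nabla H$ is the $L^2$ gradient of a Hamiltonian $H$.

\subsection{Assumptions on the manifold and on the Hamiltonian}

\begin{hyp}{M}\label{hM}
There are finitely many smooth real divergence free vector fields $\partial_j$ such that $\Delta=\sum_j\partial_j^2$. There are a lattice $\Gamma\subset\R^\ell$, a vector $\rho\in\R^\ell$, a set $\cA\subset\rho+\Gamma$ and an orthogonal decomposition $L^2(M;\C)=\bigoplus_{a\in\cA}E_a$ such that:
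\begin{itemize}
\item[i.] $E_a$ is invariant under the $\partial_j$, and $-\Delta=\lambda_a:=|a|^2-|\rho|^2$ on $E_a$;
\item[ii.] if $f\in E_a$ and $g\in E_b$, then $fg\in\bigoplus_{|c-a|\le|b|}E_c$.
\end{itemize}
\end{hyp}

The fields $\partial_j$ are not required to commute.

\begin{hyp}{H}\label{hH}
The Hamiltonian is
\begin{equation}\label{ham}
H(w)=\int_M\Big(\frac12\sum_j\gamma(w)\partial_jw\cdot\partial_jw+\sum_j\beta_j(w)\cdot\partial_jw+W(w)\Big)dx ,
\end{equation}
where $\gamma,\beta_j,W$ are smooth near $0\in\R^{2n}$. One has $\beta_j(w)=O(|w|^2)$ and $W(w)=\frac12Sw\cdot w+O(|w|^3)$, with $S$ symmetric. The matrix $\gamma(w)$ is symmetric, $\gamma(0)=1$, and
\begin{equation}\label{comp}
\gamma(w)J\gamma(w)=J .
\end{equation}
\end{hyp}

\subsection{Assumptions on the frequencies and statement}

Let $\lambda_*$ be the smallest positive eigenvalue of $-\Delta$.

\begin{hyp}{L.1}[Linear stability]\label{hL}
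One of the following holds.
\begin{itemize}
\item[(a)] $S$ is positive definite.
\item[(b)] $n=1$, $w=(q,p)$, the functions $\gamma,\beta_j,W$ depend only on $p$, and $S=\diag(0,\mu)$ with $\mu>-\lambda_*$.
\end{itemize}
\end{hyp}

In case (b) the mean of $q$ is a cyclic variable and we discard it. Thus $q$ has zero mean, the mean of the first component of $F$ is removed, and the mean $p_0$ of $p$ Poisson commutes with every function.

Let $\Sigma$ be the set of eigenvalues of $-\Delta$, with $0$ removed in case (b). For $\lambda\in\Sigma$ the matrix $\lambda+S$ is positive definite. Hence the eigenvalues of $J(\lambda+S)$ are $\pm\im\omega_\alpha(\lambda)$, where $0<\omega_1(\lambda)\le\dots\le\omega_n(\lambda)$. These numbers are the frequencies.

By Weyl's law and the pigeonhole principle we can fix, for $j\ge0$, a number $\theta_j\in[4^j,2\cdot4^j]$ at distance at least $c\,4^{-jd}$ from $\Sigma$, with $c>0$ independent of $j$. With $\theta_{-1}=0$, the \emph{bands} are the sets $\Sigma_j=\Sigma\cap[\theta_{j-1},\theta_j)$.

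\begin{definition}
A finite family of triples $(\lambda^i,\alpha_i,\sigma_i)\in\Sigma\times\{1,\dots,n\}\times\{\pm1\}$ is \emph{balanced} if $\sum_{i:\,\lambda^i\in\Sigma_j}\sigma_i=0$ for every $j$.
\end{definition}

\begin{hyp}{L.2}[Nonresonance]\label{hN}
For every $R$ there are $c,\tau>0$ such that every family of at most $R$ triples which is not balanced satisfies
\[
\Big|\sum_i\sigma_i\,\omega_{\alpha_i}(\lambda^i)\Big|\ge c\,(1+\max_i\lambda^i)^{-\tau}.
\]
\end{hyp}

We write $\norm\cdot_s$ for the norm of $H^s(M)$. The main result is the following.

\begin{theorem}\label{main}
Assume Hypotheses \ref{hM}, \ref{hH}, \ref{hL} and \ref{hN}. For every $r\in\N$ there is $s_r$ such that, for every $s\ge s_r$, there are $\e_0,C>0$ with the following property. If $0<\e:=\norm{w_0}_s<\e_0$, then \eqref{eq} has a unique solution $w\in C([-\e^{-r},\e^{-r}];H^s)$ with $w(0)=w_0$, and
\[
\norm{w(t)}_s\le C\e\qquad\text{for }|t|\le\e^{-r}.
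\]
\end{theorem}

\subsection{A comment on the structure condition}

The principal part of \eqref{eq} is $-J\gamma(w)\Delta$, so the nonlinearity contains as many derivatives as the linear part. Condition \eqref{comp} says that $J\gamma(w)$ is an almost complex structure; for $n=1$ it reads $\det\gamma=1$. If this structure is integrable, holomorphic coordinates make the principal part constant. However, the symplectic form is then in general no longer constant, and first derivatives remain in the nonlinearity. We do not assume integrability.

\section{Applications}

\subsection{Manifolds}

Let $G$ be a compact connected Lie group with a bi-invariant metric, let $G_0$ be a closed subgroup, and let $M=G/G_0$ carry the quotient metric. Such an $M$ is called a compact normal homogeneous space. All flat tori are of this form. So are round spheres, projective spaces, compact connected Lie groups, and products of these.

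These manifolds satisfy Hypothesis \ref{hM}, by standard facts of representation theory (see also \cite{BP}). Let $\partial_j$ be the Killing fields generated by an orthonormal basis of the Lie algebra; then $\sum\partial_j^2=\Delta$ is the Casimir operator. Let $\Gamma$ be the weight lattice, $\rho$ the half sum of the positive roots, and $E_a$ the isotypic component of $L^2(M)$ with highest weight $a-\rho$. Property i is the formula for the Casimir eigenvalue. If the representation labelled by $c$ occurs in the tensor product of those labelled by $a$ and $b$, then $c-a$ is a weight of the last one. Hence $|c-a|\le|b-\rho|\le|b|$, which is property ii. On a flat torus $\rho=0$ and $E_a$ is spanned by $e^{\im a\cdot x}$.

In the rest of this section $M$ is a compact normal homogeneous space.

\subsection{Models}

\begin{definition}
A set $\mathcal O$ of smooth maps is \emph{almost globally stable} for an evolution equation if for every $r$ there is $s_r$ such that, for every $s\ge s_r$, there are $\e_0,C>0$ with the following property. Every datum at $H^s$ distance $\e\in(0,\e_0)$ from $\mathcal O$ generates a solution, continuous in $H^s$ for $|t|\le\e^{-r}$, whose $H^s$ distance from $\mathcal O$ is at most $C\e$ on this interval.
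\end{definition}

Distances are computed after embedding the target in a Euclidean space.

\subsubsection{Schr\"odinger flows with a potential}

Let $\mathcal N$ be a symplectic manifold with a compatible almost complex structure and the associated metric, for instance a K\"ahler manifold. Let $u_*\in\mathcal N$.

\begin{theorem}\label{thflow}
There is a set $\mathcal Z$ of quadratic forms on $T_{u_*}\mathcal N$, of Lebesgue measure zero, with the following property. If $W\in C^\infty(\mathcal N)$ has a critical point at $u_*$ whose Hessian is positive definite and does not belong to $\mathcal Z$, then the constant map $u_*$ is almost globally stable for \eqref{flow}.
\end{theorem}

\subsubsection{The Landau--Lifshitz equation}

A biaxial ferromagnet is described by
\begin{equation}\label{LL}
\partial_tu=u\times(\Delta u-\mu_1u_1e_1-\mu_2u_2e_2),\qquad u(t):M\to S^2\subset\R^3 .
\end{equation}

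\begin{theorem}\label{thLL}
For every $\mu_1>0$ and almost every $\mu_2>0$, the ground states $u=\pm e_3$ are almost globally stable for \eqref{LL}.
\end{theorem}

\begin{remark}
By even reflection the result also holds in a rectangular box with Neumann conditions, for data whose even periodic extension belongs to $H^s$.
\end{remark}

\subsubsection{Sobolev stability of spin waves}

Let $M$ be a flat torus, let $\nu\in\R$, and consider
\begin{equation}\label{SM}
\partial_tu=u\times(\Delta u-\nu u_3e_3).
\end{equation}
For $\nu=0$ this is the Schr\"odinger map equation. Identify $\R^3$ with $\C\times\R$. For $k\in\Gamma$ and $m\in(-1,1)$ the circle of spin waves
\[
\mathcal O_{k,m}=\big\{\big(\sqrt{1-m^2}\,e^{\im(k\cdot x+\vartheta)},\,m\big)\ :\ \vartheta\in\R\big\}
\]
is invariant, with $\dot\vartheta=(\nu-|k|^2)m$.

\begin{theorem}\label{thspin}
There is a set $\mathcal Z\subset\R$ of measure zero, depending only on the torus, such that $\mathcal O_{k,m}$ is almost globally stable for \eqref{SM} whenever
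\[
\mu:=(\nu-|k|^2)(1-m^2)\in(-\lambda_*,\infty)\setminus\mathcal Z .
\]
In particular this holds
\begin{itemize}
\item[i.] for the Schr\"odinger map equation, for every $k\ne0$ and almost every $m$ such that $|k|^2(1-m^2)<\lambda_*$;
\item[ii.] for the ground states $\mathcal O_{0,0}$ of the easy plane ferromagnet, for almost every $\nu>0$.
\end{itemize}
\end{theorem}

\begin{remark}
The frequencies at a spin wave are $\sqrt{\lambda(\lambda+\mu)}$, so the wave is linearly unstable when $\mu<-\lambda_*$. The datum is not required to have the same value of $\int u_3$ as the wave.
\end{remark}

\section{Functional setting}

\subsection{Spaces and conventions}

Let $\Pi_a$ be the orthogonal projector on $E_a$, acting componentwise. We use the norms $\norm w_\sigma^2=\sum_a(1+|a|^2)^\sigma\norm{\Pi_aw}_{L^2}^2$. For $\Omega\subset\cA$ we put $\Pi_\Omega=\sum_{a\in\Omega}\Pi_a$. We denote by $\Pi_{\le K}$, $\Pi_{>K}$ and $P_N$ the projectors corresponding to $|a|\le K$, $|a|>K$ and $N\le|a|<2N$. They are functions of $\Delta$, so they preserve real functions. The norm of $\partial_j$ on $E_a$ is at most $|a|$.

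Fix $s_*=d+10$. We shall use the Sobolev embedding and the Moser estimates
\begin{equation}\label{moser}
\norm{fg}_\sigma\lesssim\norm f_\sigma\norm g_{L^\infty}+\norm f_{L^\infty}\norm g_\sigma,\qquad\norm{\phi(f)}_\sigma\lesssim\norm f_\sigma .
\end{equation}
They hold for $\sigma\ge0$; in the second one $\phi$ is smooth, $\phi(0)=0$ and $f$ is small in $L^\infty$.

In Sections \ref{secNF} and \ref{secdyn} the integer $r$ is fixed, $\e$ is small, and $w\in C([0,T];H^s)$ is a solution of \eqref{eq} such that
\begin{equation}\label{boot}
T\le\e^{-r},\qquad\sup_{0\le t\le T}\norm{w(t)}_s\le\e .
\end{equation}
By the equation, $\norm{\partial_t^lw}_{s-2l}\lesssim\e$ as long as $s-2l\ge s_*$. Implicit constants may depend on $M,H,r,s$, but not on $\e$, $w$, or the frequency $N$ introduced below. The notation $o(1)$ refers to $\e\to0$, uniformly in $w$ and $N$. \emph{Exponents denoted by $C$ never depend on $s$.}

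\subsection{Normal coordinates}

The quadratic part of $H$ is $H_2=\frac12\int(|\nabla w|^2+Sw\cdot w)$. Expand $w$ in a real orthonormal basis of eigenfunctions of $\Delta$. For $\lambda\in\Sigma$, Williamson's theorem gives a symplectic matrix $T_\lambda$ such that
\[
T_\lambda^T(\lambda+S)T_\lambda=\diag\big(\omega_1(\lambda),\dots,\omega_n(\lambda),\omega_1(\lambda),\dots,\omega_n(\lambda)\big).
\]
Both $\lambda+S$ and the $\omega_\alpha(\lambda)$ are comparable with $1+\lambda$, so $T_\lambda$ and $T_\lambda^{-1}$ are bounded uniformly in $\lambda$. We obtain complex canonical coordinates $z_i$, each attached to an eigenvalue $\lambda^i$ and an index $\alpha_i$, in which
\[
H_2=\sum_i\omega_{\alpha_i}(\lambda^i)|z_i|^2,\qquad\norm w_\sigma^2\simeq\sum_i(1+\lambda^i)^\sigma|z_i|^2 .
\]
In case (b) one adds a multiple of $p_0^2$ to the first sum and $p_0^2$ to the second. The superactions are $\mathcal J_j=\sum_{\lambda^i\in\Sigma_j}|z_i|^2$.

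\subsection{The linearized operator}

We have $F'(w)=J\cS(w)$, where $\cS(w)$ is the symmetric operator with quadratic form
\begin{equation}\label{hess}
\langle\cS(w)y,y\rangle=\int_M\Big(\sum_j\gamma(w)\partial_jy\cdot\partial_jy+2\sum_j\tilde b_jy\cdot\partial_jy+\tilde c\,y\cdot y\Big)dx .
\end{equation}
The matrices $\tilde b_j$ and $\tilde c-S$ are smooth functions of $w$ and of its first derivatives, and they vanish when these do.

\section{The normal form lemmas}\label{secNF}

\subsection{The low modes}

\begin{proposition}\label{low}
There is $\kappa\in(0,1)$, independent of $s$, with the following property. Let $L$ be the largest power of $2$ not exceeding $\e^{-\kappa}$. If $s$ is large enough and \eqref{boot} holds, then
\[
\norm{\Pi_{\le L}w(t)}_s\lesssim\norm{w(0)}_s+o(1)\e\qquad\text{for }0\le t\le T.
\]
\end{proposition}

\begin{proof}
Let $R=r+2$, let $E$ be the range of $\Pi_{\le L^2}$, and let $H_E$ be the restriction of $H$ to $E$. Its Hamiltonian vector field is $F_E=\Pi_{\le L^2}F$. Call a homogeneous polynomial map $P:E\to E$ of degree $m\ge1$ \emph{admissible} if
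\[
\norm{P(z)}_\sigma\lesssim L^C\norm z_\sigma^m\qquad\text{for }\sigma=s_*\text{ and for }\sigma=s .
\]
By polarization, if $P$ and $Q$ are admissible, so is $z\mapsto dP(z)Q(z)$, and hence so is their Lie bracket. The map $F$ is smooth from a neighbourhood of $0$ in $H^\sigma$ to $H^{\sigma-2}$. Therefore the Taylor terms of $F_E$ are admissible, and the remainder after the terms of degree less than $R$ is $O(L^4\norm z_s^R)$ in $H^s$.

\smallskip\noindent\emph{The homological equation.} Let $U$ be a real homogeneous polynomial on $E$, of degree at most $R$, whose Hamiltonian vector field is admissible. Write $U=\sum_{\mathbf n}U^{(\mathbf n)}$, where $U^{(\mathbf n)}$ is multiplied by $e^{\im\mathbf n\cdot\vartheta}$ under the rotations $z_i\mapsto e^{\im\vartheta_i}z_i$. Here $|\mathbf n|_{\ell^1}\le R$, so there are $O(L^C)$ terms. The rotations are canonical and uniformly bounded on each $H^\sigma$, and $U^{(\mathbf n)}$ is an average over them. Hence its complex vector field satisfies the same bounds as that of $U$.

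Moreover $\{H_2,U^{(\mathbf n)}\}=\pm\im(\mathbf n\cdot\omega)U^{(\mathbf n)}$. If the sum of the $\mathbf n_i$ over each band is zero, then $U^{(\mathbf n)}$ commutes with all the $\mathcal J_j$. Otherwise $|\mathbf n\cdot\omega|\gtrsim L^{-C}$, by Hypothesis \ref{hN}. Thus there is a real polynomial $\chi$, with admissible vector field, such that $\{\chi,H_2\}+U$ commutes with all the $\mathcal J_j$.

\smallskip\noindent\emph{An approximate invariant.} Look for $\chi=\chi_3+\dots+\chi_R$, with $\chi_m$ homogeneous of degree $m$, and put $\ad_\chi=\{\chi,\cdot\}$. The term of degree $m$ of the formal series $e^{\ad_\chi}H_E$ is $\{\chi_m,H_2\}+U_m$, where $U_m$ is a combination of Taylor terms of $H_E$ and of their iterated brackets with $\chi_3,\dots,\chi_{m-1}$. We can therefore choose the $\chi_m$ successively, with admissible vector fields, so that all terms of degree at most $R$ commute with the $\mathcal J_j$.

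Let $\cQ=\sum_{2^j\le L}4^{js}\mathcal J_j$, with $p_0^2$ added in case (b), and denote by $\cQ(x,y)$ the associated bilinear form. Then
\begin{equation}\label{Q}
\norm{\Pi_{\le L}z}_s^2\lesssim\cQ(z),\qquad|\cQ(x,y)|\lesssim\norm x_s\min\big(\norm y_s,\,L^s\norm y_0\big).
\end{equation}
Let $I$ be the part of degree at most $R$ of $e^{-\ad_\chi}\cQ$. Since $e^{\ad_\chi}$ preserves Poisson brackets, $dI(z)F_E(z)$ has no Taylor terms of degree at most $R$. The difference $I-\cQ$ is a finite sum of terms $\cQ(P(z),Q(z))$ of degree at least $3$, with $P,Q$ admissible. For $\norm z_s\le\e$ and $y\in E$ we deduce from \eqref{Q} that
\begin{gather*}
|I(z)-\cQ(z)|\lesssim L^C\e^3,\qquad|dI(z)F_E(z)|\lesssim L^C\e^{R+1},\\
|dI(z)y|\lesssim L^{C+s}\e\norm y_{s_*}.
\end{gather*}

\smallskip\noindent\emph{Conclusion.} The function $z=\Pi_{\le L^2}w$ solves $\dot z=F_E(z)+y$, where $y=\Pi_{\le L^2}(F(w)-F(z))$. We have
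\[
\norm y_{s_*}\lesssim\norm{w-z}_{s_*+2}\lesssim\e L^{2s_*+4-2s}.
\]
After increasing $C\ge1$, this gives $|\frac d{dt}I(z)|\lesssim L^C(\e^{r+3}+\e^2L^{-s})$. Choose $\kappa=1/(2C)$ and $s\ge(r+1)/\kappa$. Then $\cQ(z(t))\le\cQ(z(0))+O(\e^{5/2})$ for $t\le T$, and \eqref{Q} gives the result.
\end{proof}

From now on $\kappa$ and $L$ are those of Proposition \ref{low}.

\subsection{The equation on a dyadic shell}

Let $N\ge L$ be a power of $2$. We call $N$ \emph{intermediate} if $N\le\e^{-2r-2}$, and \emph{large} otherwise. Put
\begin{equation}\label{K}
c_0=\frac1{10\ell(\ell+1)},\qquad
K=\begin{cases}L^{c_0}&\text{if $N$ is intermediate},\\ N^{c_0}&\text{if $N$ is large},\end{cases}
\end{equation}
and $\delta_N=\e N^{2-s}K^{s_*-s}$. In both cases $K^2\le N$, and $\e^{-r}N^3\lesssim K^C$. Therefore, for $s$ large,
\begin{equation}\label{delta}
\e^{-r}\delta_N\lesssim\e N^{-s-1}.
\end{equation}
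Define the following subsets of $\cA$:
\begin{gather*}
\Omega=\{N/4\le|a|\le8N\},\qquad\Omega'=\{N/8\le|a|<16N\},\\
\partial\Omega=\{a\in\Omega:\ |a|\le N/4+K\ \text{ or }\ |a|\ge8N-K\}.
\end{gather*}
Finally let $m_N=\sup_{t\le T}\norm{\Pi_{\Omega'}w(t)}_0+\delta_N$.

\begin{lemma}\label{shell}
Fix $h\in\N$ and let $s$ be large enough. There are a function $v_\Omega(t)$ in the range of $\Pi_\Omega$ and a selfadjoint operator $V(t)$ on this range such that
\begin{gather}
\partial_tv_\Omega=J(-\Delta+V(t))v_\Omega+\Pi_{\partial\Omega}\,g+g',\label{shelleq}\\
\norm{v_\Omega-\Pi_\Omega w}_0\lesssim\e m_N+\delta_N,\qquad\norm g_0\lesssim Nm_N,\qquad\norm{g'}_0\lesssim\delta_N.\label{shellest}
\end{gather}
The block $\Pi_aV\Pi_{a'}$ vanishes if $|a-a'|>K$. Each block, together with its time derivatives up to order $h$, has norm $O(\e N+1)$.
\end{lemma}

\begin{proof}
\emph{Linearization.} Let $w^\flat=\Pi_{\le K}w$ and $y=\Pi_{>K}w$. Then $\norm y_{s_*}\lesssim\e K^{s_*-s}$, and
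\[
\partial_ty=J\cS(w^\flat)y+f_1+f_2,
\]
where
\[
f_1=F(w)-F(w^\flat)-F'(w^\flat)y,\qquad f_2=F(w^\flat)-\Pi_{\le K}F(w).
\]
(In case (b) we use here $F$ before the removal of the mean, which does not affect $\partial_ty$.) Since $F(w)$ is a smooth function of $w$ and of its derivatives up to order two, Taylor's formula and \eqref{moser} give
\[
\norm{f_1}_{s-2}\lesssim\e\norm y_{s_*}\lesssim\e K^{s_*-s},\qquad\norm{f_2}_{2s}\lesssim\e K^{s+2}.
\]

\smallskip\noindent\emph{Change of frame.} Let $B=\gamma(w^\flat)^{1/2}$ and $v=By$. By \eqref{comp} we have $J\gamma J^{-1}=\gamma^{-1}$, and taking square roots gives $BJB=J$. Hence $BJ=JB^{-1}$, the matrix $J^{-1}\dot BB^{-1}$ is symmetric, and
\[
\partial_tv=J\big(B^{-1}\cS(w^\flat)B^{-1}+J^{-1}\dot BB^{-1}\big)v+Bf_1+Bf_2 .
\]
The leading term of \eqref{hess} becomes $\sum_j|\partial_jv+B(\partial_jB^{-1})v|^2$. So the operator in parentheses equals $-\Delta+V_0$, where
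\[
V_0v=\sum_j\big(b_j^T\partial_jv-\partial_j(b_jv)\big)+cv .
\]
Here $c$ is symmetric, $\norm{b_j}_{s-1}\lesssim\e$ and $\norm c_{s-2}\lesssim1$. For $l\le h$ and $s$ large we also have $\norm{\partial_t^lb_j}_{s_*}\lesssim\e$ and $\norm{\partial_t^lc}_{s_*}\lesssim1$.

By \eqref{moser}, $Bf_1$ and $Bf_2$ satisfy the same bounds as $f_1$ and $f_2$. Since $K^2\le N$, it follows that
\[
\norm{\Pi_\Omega(Bf_1+Bf_2)}_0\lesssim\e N^{2-s}K^{s_*-s}+\e N^{-2s}K^{s+2}\lesssim\delta_N .
\]

\smallskip\noindent\emph{Truncation.} Let $V_1$ be obtained from $V_0$ by applying $\Pi_{\le K}$ to the coefficients $b_j$ and $c$. The discarded coefficients are $O(K^{s_*-s})$ in $L^\infty$, while $\norm v_s\lesssim\e$ and $\norm v_{s_*}\lesssim\e K^{s_*-s}$. By \eqref{moser}, $\norm{(V_0-V_1)v}_{s-2}\lesssim\e K^{s_*-s}$, so this term also contributes $O(\delta_N)$ on $\Omega$. Set
\[
v_\Omega=\Pi_\Omega v,\qquad V=\Pi_\Omega V_1\Pi_\Omega,\qquad g=J\Pi_\Omega V_1(1-\Pi_\Omega)v .
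\]
By Hypothesis \ref{hM}, $V_1$ only connects labels at distance at most $K$. This gives the properties of $V$. It also shows that $g=\Pi_{\partial\Omega}g$ and $\norm g_0\lesssim N\norm{\Pi_{\Omega_K}v}_0$, where $\Omega_K$ is the $K$-neighbourhood of $\Omega$.

Finally $v-y=\big(\Pi_{\le K}(B-1)\big)y+(\Pi_{>K}B)y$. On $\Omega_K$, the first term only involves modes of $w$ in $\Omega'$ and is $O(\e m_N)$. The second is $O(\delta_N)$ there, by \eqref{moser}. Since $y=w$ on $\Omega_K$, this proves \eqref{shellest}.
\end{proof}

\subsection{A time dependent linear normal form}

Complexify the range of $\Pi_\Omega$, and split $\C^{2n}$ into the orthogonal eigenspaces $J=\im\sigma$, $\sigma=\pm1$. An operator $Y$ is then a matrix of blocks $Y_{AA'}$ with indices $A=(a,\sigma)$. The operator $A_0=-J\Delta$ is diagonal, with entries $\im\sigma\lambda_a$. We use the norm
\[
|Y|=\max\Big(\sup_A\sum_{A'}\norm{Y_{AA'}},\ \sup_{A'}\sum_A\norm{Y_{AA'}}\Big),
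\]
which is submultiplicative and dominates the operator norm. We say that $Y$ has \emph{width} $K'$ if $Y_{AA'}=0$ for $|a-a'|>K'$.

Let $\mathfrak g$ be the real Lie algebra of the operators $Y$ such that $J^{-1}Y$ is selfadjoint. An element of $\mathfrak g$ which commutes with $J$ is skew-adjoint.

Let $D\ge1$, and let $\mathcal P$ be a symmetric set of pairs $(A,A')$, all with $\sigma=\sigma'$, such that
\begin{equation}\label{div}
|\sigma\lambda_a-\sigma'\lambda_{a'}|\ge D\qquad\text{for }(A,A')\notin\mathcal P .
\end{equation}
Put $\eta=K^\ell(\e N+1)/D$. By Lemma \ref{shell}, $|\partial_t^lV|\lesssim D\eta$ for $l\le h$. Note also that $D\eta\ge1$.

\begin{lemma}\label{NF}
Assume $\eta\le1$. There are $X(t),Z(t)\in\mathfrak g$, of width $hK$, such that $Z_{AA'}=0$ for $(A,A')\notin\mathcal P$ and
\begin{gather*}
e^X(A_0+JV)e^{-X}+(\partial_te^X)e^{-X}=A_0+Z+\mathcal R,\\
|X|\lesssim\eta,\qquad|Z|+|\dot Z|\lesssim D\eta,\qquad|\mathcal R|\lesssim D\eta^{h+1}.
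\end{gather*}
\end{lemma}

\begin{proof}
Look for $X=X_1+\dots+X_h$. With $\ad_X=[X,\cdot]$, the left hand side is
\begin{equation}\label{lie}
\sum_{p\ge0}\frac{\ad_X^p(A_0+JV)}{p!}+\sum_{p\ge0}\frac{\ad_X^p\dot X}{(p+1)!}.
\end{equation}
Give weight $0$ to $A_0$, weight $1$ to $JV$, weight $j$ to $X_j$ and weight $j+1$ to $\dot X_j$. For $1\le j\le h$, the part of weight $j$ of \eqref{lie} is $[X_j,A_0]+Y_j$, where $Y_j\in\mathfrak g$ only involves $A_0$, $V$ and $X_1,\dots,X_{j-1}$. Let $Z_j$ be the restriction of $Y_j$ to the pairs in $\mathcal P$, and set
\[
(X_j)_{AA'}=\frac{(Y_j)_{AA'}}{\im(\sigma\lambda_a-\sigma'\lambda_{a'})}\quad\text{if }(A,A')\notin\mathcal P,\qquad(X_j)_{AA'}=0\quad\text{otherwise}.
\]
Then $X_j,Z_j\in\mathfrak g$ and $[X_j,A_0]=Z_j-Y_j$.

We claim that $Y_j$ has width $jK$, and that $|\partial_t^lY_j|\lesssim D\eta^j$ for $l\le h+1-j$. This holds for $Y_1=JV$. If it holds for an index $i$, then $Z_i$ and $[X_i,A_0]$ satisfy the same bounds. By \eqref{div}, $X_i$ satisfies them without the factor $D$, and in particular $|\partial_t^l\dot X_i|\lesssim\eta^i\le D\eta^{i+1}$ for $l\le h-i$. Every term of $Y_j$ is obtained from one of $[X_i,A_0]$, $JV$, $\dot X_i$ by commutation with some of the $X_{i'}$, where $i,i'<j$. The claim follows by induction.

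Take $Z=\sum_jZ_j$. The same count bounds each term of weight $j>h$ containing $p$ commutators by $C_1^{p+1}D\eta^j$, for some constant $C_1$. Thanks to the factorials in \eqref{lie}, the sum of these terms is $O(D\eta^{h+1})$.
\end{proof}

\section{From the normal forms to almost global existence}\label{secdyn}

The following form of Bourgain's clustering lemma is proved in Appendix \ref{appcl}. What matters is that the bound is linear in $D$.

\begin{lemma}\label{cluster}
Let $K',D\ge1$, and let $a_0,\dots,a_p\in\rho+\Gamma$ satisfy
\[
|a_{i+1}-a_i|\le K',\qquad\big||a_{i+1}|^2-|a_i|^2\big|\le D\qquad(0\le i<p).
\]
Then $|a_p-a_0|\le C_\Gamma(K')^{\ell(\ell+1)}D$, where $C_\Gamma$ only depends on $\Gamma$.
\end{lemma}

We now construct a cutoff which is almost invariant and does not feel the boundary of the shell.

\begin{lemma}\label{cut}
For every dyadic $N\ge L$ one can choose $D$, $\mathcal P$ and $h$ in Lemma \ref{NF}, with $h$ bounded independently of $s,\e,N$, so that $\eta=o(1)$ and $|\mathcal R|\lesssim\e^{r+1}$. Moreover there is an operator $\Phi(t)$, of norm at most $1$, which commutes with $A_0+Z(t)$ and satisfies
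\begin{equation}\label{Phi}
\norm{P_N(1-\Phi)}=o(1),\qquad\|\dot\Phi\|+N\norm{\Phi e^X\Pi_{\partial\Omega}}\lesssim\e^{r+1}.
\end{equation}
\end{lemma}

\begin{proof}
Pairs with $\sigma\ne\sigma'$ have divisor $\lambda_a+\lambda_{a'}\ge N^2/10$. Hence \eqref{div} holds for both the choices below.

\smallskip\noindent\textbf{Case 1: $N$ is intermediate.} Take $D=NL^{-1/2}$, and let $\mathcal P$ consist of the pairs with $\sigma=\sigma'$ and $|\lambda_a-\lambda_{a'}|\le D$. Since $L\le\e^{-1}$ and $L\le N$, we have $\eta\le2K^\ell L^{-1/2}\le L^{-1/3}$. Fix an integer $h\ge9(r+1)/\kappa$. Then $D\eta^{h+1}\le N\eta^{h+1}\lesssim\e^{r+1}$.

Join two labels of $\Omega$ if $|a-a'|\le hK$ and $|\lambda_a-\lambda_{a'}|\le D$. By Lemma \ref{cluster} and \eqref{K}, the connected components of this graph have diameter $O(L^{1/10}D)=o(N)$. Let $\Phi$ be the projector on the union of the components which meet $\{N\le|a|<2N\}$. It does not depend on time, it commutes with $A_0+Z$, and $P_N(1-\Phi)=0$.

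The labels in the range of $\Phi$ satisfy $N/2\le|a|\le4N$. The Taylor polynomial of degree $h$ of $e^X$ has width $h^2K=o(N)$, so it does not connect them with $\partial\Omega$. Thus $\norm{\Phi e^X\Pi_{\partial\Omega}}\lesssim\eta^{h+1}$, and \eqref{Phi} follows.

\smallskip\noindent\textbf{Case 2: $N$ is large.} Take $D=N^2/10$ and $h=2$, and let $\mathcal P$ consist of all pairs with $\sigma=\sigma'$. Then $\eta\lesssim N^{-19/20}$, so
\begin{equation}\label{largeN}
\eta+N\eta^2+D\eta^3\lesssim N^{-1/2}\le\e^{r+1}.
\end{equation}
Write $A_0+Z=N^2J(U_0+U_1)$, with $U_0=-\Delta/N^2$. The operator $U_1$ is selfadjoint, commutes with $J$, has width $2K$, and $\norm{U_1}+\|\dot U_1\|\lesssim\eta$. Fix $f\in C_c^\infty((1/4,16);[0,1])$ with $f=1$ on $[1/2,5]$, and let $\Phi=f(U_0+U_1)$. It commutes with $A_0+Z$.

Represent $f(U)$ as a Fourier integral of the unitary operators $e^{\im\xi U}$ and use Duhamel's formula. This gives, with constants depending only on $f$,
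\[
\|\dot\Phi\|\lesssim\|\dot U_1\|,\qquad\Phi=f(U_0)+\Phi_1+O(\norm{U_1}^2),\qquad\norm{\Phi_1}\lesssim\norm{U_1}.
\]
Here $(\Phi_1)_{AA'}$ is $(U_1)_{AA'}$ times the divided difference of $f$ at $\lambda_a/N^2$ and $\lambda_{a'}/N^2$. Since $P_Nf(U_0)=P_N$, the first estimate in \eqref{Phi} holds. Both $f(U_0)$ and $\Phi_1$ vanish on the labels within distance $2K$ of $\partial\Omega$, and $e^X=1+X+O(\eta^2)$. Therefore $\norm{\Phi e^X\Pi_{\partial\Omega}}\lesssim\eta^2$, and \eqref{largeN} concludes the proof.
\end{proof}

\begin{proposition}\label{high}
If $s$ is large enough and \eqref{boot} holds, then for every dyadic $N\ge L$
\begin{equation}\label{dyadic}
\sup_{t\le T}\norm{P_Nw(t)}_0\lesssim\norm{\Pi_{\Omega'}w(0)}_0+o(1)\sup_{t\le T}\norm{\Pi_{\Omega'}w(t)}_0+\e N^{-s-1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\zeta=\Phi e^Xv_\Omega$. By \eqref{shelleq} and Lemmas \ref{NF} and \ref{cut},
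\[
\dot\zeta-(A_0+Z)\zeta=(\dot\Phi+\Phi\mathcal R)e^Xv_\Omega+\Phi e^X(\Pi_{\partial\Omega}g+g').
\]
By \eqref{shellest} and \eqref{Phi}, the right hand side has norm $O(\e^{r+1}m_N+\delta_N)$. The operator $A_0+Z$ belongs to $\mathfrak g$ and commutes with $J$, so it is skew-adjoint. Hence
\[
\norm{\zeta(t)}_0\le\norm{\zeta(0)}_0+O(\e m_N+\e^{-r}\delta_N).
\]
Moreover $\norm{\zeta(0)}_0\lesssim\norm{v_\Omega(0)}_0$, and $\norm{P_Nv_\Omega}_0\le\norm\zeta_0+o(1)m_N$ by \eqref{Phi} and the bound on $X$. We conclude using \eqref{shellest} and \eqref{delta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We consider positive times; negative times are treated by changing $J$ into $-J$.

Assume first \eqref{boot}, and put $x_N=N^s\sup_t\norm{P_Nw(t)}_0\le\e$ and $b_N=N^s\norm{\Pi_{\Omega'}w(0)}_0$. By \eqref{dyadic}, for $N\ge L$,
\begin{equation}\label{seq}
x_N\le C_1\big(b_N+\e N^{-1}\big)+o(1)\sum_{N/8\le N'\le8N}x_{N'} .
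\end{equation}
We bound by $\e$ the terms with $N'<L$, which only occur for $N\le4L$. The remaining sum defines a positive operator of norm $o(1)$ on both $\ell^\infty$ and $\ell^2$. Since $(x_N)$ is bounded, we can iterate \eqref{seq}, and obtain $\norm{(x_N)_{N\ge L}}_{\ell^2}\lesssim\norm{w(0)}_s+o(1)\e$. Together with Proposition \ref{low} this gives, for $\e$ small,
\begin{equation}\label{apriori}
\sup_{t\le T}\norm{w(t)}_s\le C_*\norm{w(0)}_s+\e/4 ,
\end{equation}
where $C_*\ge1$ does not depend on $\e$.

Now let $w_0\in H^s$ be small, and apply this with $\e$ equal to $4C_*\norm{w_0}_s$. Let $\sigma$ be the odd integer with $s<\sigma\le s+2$, and let $w^{(p)}$ be the solution with datum $\Pi_{\le p}w_0$ given by Lemma \ref{local}. By \eqref{apriori} and a continuity argument, $\norm{w^{(p)}(t)}_s\le\e/2$ as long as it exists and $t\le\e^{-r}$. By Lemma \ref{local} it therefore exists on $[0,\e^{-r}]$, and the sequence $w^{(p)}$ converges there uniformly in $H^1$.

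The numbers $b_N$ of $w^{(p)}$ are bounded by those of $w_0$. So the iteration of \eqref{seq} bounds the corresponding $x_N$ by a fixed square summable sequence, and the convergence holds in $C([0,\e^{-r}];H^s)$. The limit is the required solution, and it is unique by Lemma \ref{local}. Applying the result with $r+1$ in place of $r$ removes the constant $4C_*$ from the time of existence.
\end{proof}

\section{Proofs of the applications}

\subsection{The nonresonance condition}

The next lemma is an algebraic variant of the argument of Delort and Szeftel \cite{DS}.

\begin{lemma}\label{nonres}
Let $\mathcal T$ be either the space of all real symmetric $2n\times2n$ matrices, or, for $n=1$, the line $\{\diag(\mu_1,\mu):\mu\in\R\}$, with $\mu_1\ge0$ fixed. If $\mu_1=0$, remove $0$ from $\Sigma$. Then Hypothesis \ref{hN} holds for almost every $S\in\mathcal T$ such that $\lambda+S>0$ for all $\lambda\in\Sigma$.
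\end{lemma}

\begin{proof}
\emph{Step 1: separated eigenvalues.} Fix integers $n_{j\alpha}$, $1\le j\le p$, $1\le\alpha\le n$, not all zero. For $x\in\C^p$ consider
\[
f(x;S)=\sum_{j,\alpha}n_{j\alpha}\,\omega_\alpha(x_j),
\]
where $\pm\im\omega_\alpha(x_j)$ are the eigenvalues of $J(x_j+S)$. Let $P(x;S)$ be the product of the values of $f$ over all choices, for each $j$, of the signs and of the ordering of the $\omega_\alpha(x_j)$. For each $j$ it is a symmetric polynomial in the $\omega_\alpha(x_j)^2$. Hence it is a polynomial in $(x,S)$.

Put $V(x)=\prod_{i<j}(x_i-x_j)$, multiplied by $\prod_j(x_j+\mu_1)$ when $\mathcal T$ is a line. We claim that $P(x;\cdot)$ does not vanish identically on $\mathcal T$ if $V(x)\ne0$. It is enough to check this on the complexification of $\mathcal T$. Take $S=\diag(a_1,\dots,a_n,b_1,\dots,b_n)$, where the $a_\alpha$ are fixed and $x_j+a_\alpha\ne0$; in the case of the line, $a_1=\mu_1$. The frequencies are then nonzero multiples of $\sqrt{x_j+b_\alpha}$. As functions of $b$ in a small ball avoiding the branch points, these square roots are linearly independent, because continuation around $b_\alpha=-x_j$ changes the sign of exactly one of them. So no factor of $P$ vanishes identically, and the claim follows.

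By Hilbert's Nullstellensatz, a power of $V$ belongs to the ideal generated by the coefficients of $P(x;\cdot)$. Consequently, for every ball $\mathcal B\subset\mathcal T$,
\[
\sup_{\mathcal B}|P(x;\cdot)|\gtrsim|V(x)|^C(2+|x|)^{-C'}
\]
for some $C,C'$. By the Remez inequality \cite{BrG}, a nonzero real polynomial of degree at most $D_0$ satisfies
\[
\operatorname{meas}\{S\in\mathcal B:\ |P(S)|\le\xi\sup_{\mathcal B}|P|\}\lesssim\xi^{1/D_0},\qquad 0<\xi<1 .
\]
Apply this to each tuple $x$ of distinct elements of $\Sigma$, with $\xi$ a large negative power of $2+|x|$. By Weyl's law the measures are summable. The Borel--Cantelli lemma then gives, for almost every $S$, a polynomial lower bound for $|P(x;S)|$ in terms of $|V(x)|$ and $(2+|x|)^{-1}$, valid for all such $x$. Each factor of $P$ is $O(2+|x|)$.

We conclude that for almost every $S$ and every $R$ there are $c\in(0,1)$ and $C\ge1$ such that
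\begin{equation}\label{sep}
|f(x;S)|\ge c\,(\delta/\Theta)^C .
\end{equation}
This holds whenever $p\le R$, $0<\sum|n_{j\alpha}|\le R$, $0<\delta\le1$, $\Theta\ge2$, and the $x_j\in\Sigma\cap[0,\Theta]$ are at mutual distance at least $\delta$.

\smallskip\noindent\emph{Step 2: merging close eigenvalues.} Consider a family of at most $R$ triples which is not balanced, and let $\Theta=2+\max\lambda^i$. The numbers $\pm\omega_\alpha(\lambda)$ are the eigenvalues of the Hermitian matrix $\im(\lambda+S)^{1/2}J(\lambda+S)^{1/2}$. Hence
\[
|\omega_\alpha(\lambda)-\omega_\alpha(\lambda')|\lesssim\Theta|\lambda-\lambda'|\qquad\text{for }\lambda,\lambda'\in\Sigma\cap[0,\Theta].
\]
For a small constant $c_1$ set $\delta_0=c_1\Theta^{-d}$ and $\delta_{l+1}=c_1(\delta_l/\Theta)^{C+1}$. Two of the $\lambda^i$ at distance less than $\delta_0$ lie in the same band. There is $l\le R^2$ such that no distance $|\lambda^i-\lambda^{i'}|$ belongs to $[\delta_{l+1},\delta_l)$. Since $2\delta_{l+1}<\delta_l$, the relation $|\lambda^i-\lambda^{i'}|<\delta_{l+1}$ is an equivalence relation, and each class lies in one band.

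Replace each $\lambda^i$ by a fixed representative of its class. The sum $\sum\sigma_i\omega_{\alpha_i}(\lambda^i)$ changes by $O(\Theta\delta_{l+1})$ and takes the form $f(x;S)$. Its coefficients are not all zero, because the family is not balanced. By \eqref{sep}, and for $c_1$ small, the original sum has modulus at least $\frac c2(\delta_l/\Theta)^C$. This is bounded below by a constant times a fixed negative power of $\Theta$.
\end{proof}

\subsection{Schr\"odinger flows and the Landau--Lifshitz equation}

\begin{proof}[Proof of Theorems \ref{thflow} and \ref{thLL}]
Take Darboux coordinates $w$ centred at $u_*$, and let $\gamma(w)$ be the matrix of the metric. Compatibility means that $\mathbf J=\pm J\gamma$, the sign being fixed by the conventions. So $\mathbf J^2=-1$ is \eqref{comp}. A linear symplectic change of coordinates gives $\gamma(0)=1$.

The energy $\int(\frac12|du|^2+W(u)-W(u_*))$ has the form \eqref{ham}, with $\beta_j=0$ and with $S$ the Hessian of $W$. Its gradient for the metric of $\mathcal N$ is $\gamma^{-1}\nabla H=-\tau(u)+\nabla W(u)$. Thus \eqref{flow} is \eqref{eq}, up to the direction of time. Hypothesis \ref{hL}(a) holds, and Hypothesis \ref{hN} holds for almost every $S$ by Lemma \ref{nonres}. By \eqref{moser}, the $H^s$ distance from $u_*$ is equivalent to $\norm w_s$ when either is small. Theorem \ref{thflow} follows from Theorem \ref{main}.

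Equation \eqref{LL} is the case $\mathcal N=S^2$, $\mathbf J(u)=u\times\cdot$ and $W=\frac12(\mu_1u_1^2+\mu_2u_2^2)$. At $\pm e_3$ we can take $S=\diag(\mu_1,\mu_2)$, and we use the second case of Lemma \ref{nonres}.
\end{proof}

\subsection{Spin waves}

\begin{proof}[Proof of Theorem \ref{thspin}]
Let $b=\sqrt{1-m^2}$. A map close to $\mathcal O_{k,m}$ can be written as
\[
u=\Big(\sqrt{1-u_3^2}\;e^{\im(k\cdot x+q/b)},\,u_3\Big),\qquad u_3=m+bp,
\]
with $q,p$ real functions on the torus. The area form of the sphere is $\pm dq\wedge dp$, so \eqref{SM} is canonical in these variables, with Hamiltonian $\frac12\int(|\nabla u|^2+\nu u_3^2)$. Up to a constant, the latter equals
\[
H(q,p)+(\nu-|k|^2)mb\int p\,dx-2m\int p\;k\cdot\nabla q\,dx,
\]
where
\[
H=\int\Big(\frac{1-u_3^2}{2b^2}|\nabla q|^2+\frac{b^2}{2(1-u_3^2)}|\nabla p|^2-bp^2\,k\cdot\nabla q+\frac\mu2p^2\Big)dx .
\]
The two additional terms Poisson commute with $H$ and with each other. They generate the addition of constants to $q$ and the translations of the torus. These maps do not change the $H^s$ norm of $(q,p)$, with $q$ taken modulo constants, and this norm is equivalent to the distance of $u$ from $\mathcal O_{k,m}$. So it is enough to study $H$.

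The Hamiltonian $H$ satisfies Hypothesis \ref{hH}, since $\det\gamma=1$, and Hypothesis \ref{hL}(b). Hypothesis \ref{hN} holds for almost every $\mu>-\lambda_*$, by Lemma \ref{nonres} with $\mu_1=0$. We apply Theorem \ref{main}, and recover the mean of $q$ by an integration in time.
\end{proof}

\appendix

\section{Local theory}

Results of the following kind are well known \cite{SSB,DW,Chi,FI2}. We include a proof in the form needed above.

\begin{lemma}\label{local}
Let $\sigma=2m+1\ge4s_*$ be an odd integer. There is $\delta>0$ such that every $w_0\in H^\sigma$ with $\norm{w_0}_{\sigma-2}\le\delta$ generates a solution of \eqref{eq} which is locally bounded in $H^\sigma$ and continuous in $H^{\sigma'}$ for all $\sigma'<\sigma$. It can be continued as long as $\norm{w(t)}_{\sigma-2}\le\delta$. Moreover, any two solutions which are small in $H^{s_*}$ satisfy
\[
\norm{w(t)-w'(t)}_1\le C_1e^{C_1|t|}\norm{w(0)-w'(0)}_1 .
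\]
\end{lemma}

\begin{proof}
\emph{A linear estimate.} Let $\Pi$ be the identity or a projector $\Pi_{\le K}$. Let $\cS(t)$ be an operator $\cS(w(t))$, or an average of such operators, with $w$ small in $H^{s_*}$ and $\partial_tw$ bounded in $H^{s_*-2}$. By \eqref{hess}, if $C_0$ is large, $\mathcal E(y)=\langle\cS y,y\rangle+C_0\norm y_0^2$ is equivalent to $\norm y_1^2$. If $y=\Pi y$ solves $\partial_ty=J\Pi\cS y+f$, then
\begin{equation}\label{en}
\Big|\frac d{dt}\mathcal E(y)\Big|\lesssim\norm y_1^2+\norm y_1\norm f_1 ,
\end{equation}
because $\langle\cS y,J\Pi\cS y\rangle=0$ and the forms of $\cS$ and $\dot\cS$ are bounded on $H^1$. In case (b) the removal of the mean of $q$ has no effect, since $\cS$ annihilates the constant vector $(1,0)$.

The difference of two solutions satisfies this equation with $f=0$ and $\cS=\int_0^1\cS(\vartheta w+(1-\vartheta)w')\,d\vartheta$. This proves the last assertion.

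\smallskip\noindent\emph{Time derivatives.} Consider the Galerkin system $\partial_tw=\Pi F(w)$, on an interval on which $\norm w_{\sigma-2}\le2\delta$. Let $w_j=\partial_t^jw$ and $A=J(-\Delta+S)$. We claim that
\begin{equation}\label{tder}
\norm{w_j-A^jw}_{\sigma-2j}\lesssim\delta\norm w_\sigma\quad(j\le m),\qquad\norm{w_j}_{\sigma-2-2j}\lesssim\delta\quad(j\le m-1).
\end{equation}
For $j\le1$ this follows from \eqref{moser}. Give to $\partial^\alpha w_i$ the weight $|\alpha|+2i$. For $j\ge1$, the difference $w_{j+1}-Aw_j$ is the projection of a sum of products, each made of a smooth function of $w$ and of at least two factors $\partial^\alpha w_i$, with $i\le j$ and total weight at most $2j+2$.

By induction the factor of largest weight is $O(\norm w_\sigma)$ in $H^{\sigma-2j-2}$. The other factors have weight at most $j+1$, so they are $O(\delta)$ in $H^{\sigma-3-j}$. This exponent exceeds $d/2$ and is at least $\sigma-2j-2$, so these factors act as multipliers on $H^{\sigma-2j-2}$. This gives the first estimate for $j+1$. The second is obtained in the same way, with the factor of largest weight bounded by $O(\delta)$ in $H^{\sigma-2j-4}$.

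\smallskip\noindent\emph{Conclusion.} We have $\partial_tw_m=J\Pi\cS(w)w_m+f$, where each term of $f$ has at least two factors containing a time derivative. Each factor then has weight at most $2m$, and the same argument gives $\norm f_1\lesssim\norm w_\sigma$. By \eqref{tder}, for $\delta$ small, $\mathcal E(w_m)+\norm w_0^2\simeq\norm w_\sigma^2$. So \eqref{en} yields
\[
\norm{w(t)}_\sigma\le C_1e^{C_1|t|}\norm{w_0}_\sigma ,
\]
uniformly in the truncation. Since $\norm{\partial_tw}_{\sigma-2}\lesssim\norm w_\sigma$, the condition $\norm w_{\sigma-2}\le2\delta$ persists for a time depending only on $\norm{w_0}_\sigma$. By compactness the Galerkin solutions converge, along a subsequence, to a solution of \eqref{eq}.

The computation leading to the exponential bound is also the source of the continuation statement. If the solution satisfies $\norm{w}_{\sigma-2}\le\delta$ on an interval, then by uniqueness and a continuity argument the Galerkin solutions converge to it in $H^{\sigma-2}$ on every compact subinterval, and stay below $2\delta$ there. Hence the bound in $H^\sigma$ holds on the whole interval, and the solution extends beyond any finite endpoint.
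\end{proof}

\section{Clusters in the lattice. Proof of Lemma \ref{cluster}}\label{appcl}

Call \emph{chain} a sequence as in the statement, and \emph{steps} the vectors $k_i=a_{i+1}-a_i\in\Gamma$. From $|a_{i+1}|^2-|a_i|^2=2a_i\cdot k_i+|k_i|^2$ we get
\[
|a_i\cdot k_i|\le D+(K')^2 .
\]
Let $R_j$ be the supremum of the distance between the endpoints of the chains whose steps span a space of dimension at most $j$. Clearly $R_0=0$.

Consider a chain whose steps span a space $E$ of dimension $j\ge1$, and take its shortest initial segment whose steps span $E$. Every shorter initial segment spans a space of smaller dimension. Hence each step $k_i$ of this segment starts at a point $a_i$ within distance $R_{j-1}$ of $a_0$, and therefore
\[
|a_0\cdot k_i|\le D+(K')^2+K'R_{j-1}.
\]
Choose a basis of $E$ among these steps. Its exterior product is a nonzero element of the lattice $\bigwedge^j\Gamma$, so its norm is bounded below by a constant depending only on $\Gamma$. The vectors of the dual basis of $E$ thus have norm $O((K')^{j-1})$. It follows that the orthogonal projection of $a_0$ on $E$ has norm
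\[
O\big((K')^{j+1}(D+R_{j-1})\big).
\]
Reversing the chain, we get the same bound for the projection of $a_p$. Since $a_p-a_0\in E$, we conclude that $R_j\lesssim(K')^{j+1}(D+R_{j-1})$. The lemma follows by induction on $j\le\ell$, because $\sum_{j=1}^\ell(j+1)\le\ell(\ell+1)$. \qed

\begin{thebibliography}{99}

\bibitem{Bam} D. Bambusi, \emph{Birkhoff normal form for some nonlinear PDEs}, Comm. Math. Phys. 234 (2003).

\bibitem{BBGI} D. Bambusi, J. Bernier, B. Gr\'ebert, R. Imekraz, \emph{Almost global existence for Hamiltonian PDEs on compact manifolds}, preprint (2025).

\bibitem{BDGS} D. Bambusi, J.-M. Delort, B. Gr\'ebert, J. Szeftel, \emph{Almost global existence for Hamiltonian semilinear Klein--Gordon equations with small Cauchy data on Zoll manifolds}, Comm. Pure Appl. Math. 60 (2007).

\bibitem{BFLM} D. Bambusi, R. Feola, B. Langella, F. Monzani, \emph{Almost global existence for some Hamiltonian PDEs on manifolds with globally integrable geodesic flow}, arXiv preprint (2024).

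\bibitem{BFM} D. Bambusi, R. Feola, R. Montalto, \emph{Almost global existence for some Hamiltonian PDEs with small Cauchy data on general tori}, Comm. Math. Phys. 405 (2024).

\bibitem{BG} D. Bambusi, B. Gr\'ebert, \emph{Birkhoff normal form for partial differential equations with tame modulus}, Duke Math. J. 135 (2006).

\bibitem{BL} D. Bambusi, B. Langella, \emph{Growth of Sobolev norms in quasi-integrable quantum systems}, Ann. Sci. \'Ec. Norm. Sup\'er. (2025).

\bibitem{BLM} D. Bambusi, B. Langella, R. Montalto, \emph{Growth of Sobolev norms for unbounded perturbations of the Schr\"odinger equation on flat tori}, J. Differential Equations 318 (2022).

\bibitem{BIKT} I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. 173 (2011).

\bibitem{BFG} J. Bernier, E. Faou, B. Gr\'ebert, \emph{Long time behavior of the solutions of NLW on the $d$-dimensional torus}, Forum Math. Sigma 8 (2020).

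\bibitem{BD} M. Berti, J.-M. Delort, \emph{Almost global solutions of capillary-gravity water waves equations on the circle}, Springer, 2018.

\bibitem{BM} M. Berti, A. Maspero, \emph{Long time dynamics of Schr\"odinger and wave equations on flat tori}, J. Differential Equations 267 (2019).

\bibitem{BMM} M. Berti, A. Maspero, F. Murgante, \emph{Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence}, Ann. PDE 10 (2024).

\bibitem{BP} M. Berti, M. Procesi, \emph{Nonlinear wave and Schr\"odinger equations on compact Lie groups and homogeneous spaces}, Duke Math. J. 159 (2011).

\bibitem{Bou} J. Bourgain, \emph{On growth of Sobolev norms in linear Schr\"odinger equations with smooth time dependent potential}, J. Anal. Math. 77 (1999).

\bibitem{BrG} Yu. Brudnyi, M. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973).

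\bibitem{CGIS} Y. Cacchi\`o, F. Giuliani, F. Iandoli, R. Scandone, \emph{Long time strong Sobolev instability for quasilinear NLS}, arXiv:2609.37593.

\bibitem{Chi} H. Chihara, \emph{Schr\"odinger flow into almost Hermitian manifolds}, Bull. Lond. Math. Soc. 45 (2013).

\bibitem{Del1} J.-M. Delort, \emph{A quasi-linear Birkhoff normal forms method. Application to the quasi-linear Klein--Gordon equation on $S^1$}, Ast\'erisque 341 (2012).

\bibitem{Del2} J.-M. Delort, \emph{Quasi-linear perturbations of Hamiltonian Klein--Gordon equations on spheres}, Mem. Amer. Math. Soc. 234 (2015).

\bibitem{DS} J.-M. Delort, J. Szeftel, \emph{Long-time existence for small data nonlinear Klein--Gordon equations on tori and spheres}, Int. Math. Res. Not. (2004).

\bibitem{DW} W. Ding, Y. Wang, \emph{Local Schr\"odinger flow into K\"ahler manifolds}, Sci. China Ser. A 44 (2001).

\bibitem{FGL} E. Faou, L. Gauckler, C. Lubich, \emph{Sobolev stability of plane wave solutions to the cubic nonlinear Schr\"odinger equation on a torus}, Comm. Partial Differential Equations 38 (2013).

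\bibitem{FGI} R. Feola, B. Gr\'ebert, F. Iandoli, \emph{Long time solutions for quasilinear Hamiltonian perturbations of Schr\"odinger and Klein--Gordon equations on tori}, Anal. PDE 16 (2023).

\bibitem{FI1} R. Feola, F. Iandoli, \emph{Long time existence for fully nonlinear NLS with small Cauchy data on the circle}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 22 (2021).

\bibitem{FI2} R. Feola, F. Iandoli, \emph{Local well-posedness for the quasi-linear Hamiltonian Schr\"odinger equation on tori}, J. Math. Pures Appl. 157 (2022).

\bibitem{FM} R. Feola, R. Montalto, \emph{Quadratic lifespan and growth of Sobolev norms for derivative Schr\"odinger equations on generic tori}, J. Differential Equations 312 (2022).

\bibitem{FMM} R. Feola, R. Montalto, F. Murgante, \emph{Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves}, arXiv:2604.20968.

\bibitem{IP} A. Ionescu, F. Pusateri, \emph{Long-time existence for multi-dimensional periodic water waves}, Geom. Funct. Anal. 29 (2019).

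\bibitem{SSB} P.-L. Sulem, C. Sulem, C. Bardos, \emph{On the continuous limit for a system of classical spins}, Comm. Math. Phys. 107 (1986).

\end{thebibliography}
\end{document}
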